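\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\spin}{spin}
\DeclareMathOperator{\Eu}{Eu}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A Lax operator and the AGT conjecture with surface operators]
{A Lax type operator for quantum affine $W$-algebras and the AGT conjecture with surface operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

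\begin{abstract}
For an arbitrary nilpotent element $f$ of $\mf{gl}_N$ we construct a matrix polynomial $L(z)$ whose coefficients freely generate the quantum affine $W$-algebra of $f$. It is a vertex algebra counterpart of the generalized quasideterminant of De Sole, Kac and Valeri. We use it to compute the Gram determinants of the Verma modules, and to prove that the norm of the Whittaker vector is the instanton partition function of the pure $U(N)$ gauge theory with a surface operator of arbitrary type. This identity was conjectured by Braverman, Feigin, Finkelberg and Rybnikov, by Wyllard, and by Kanno and Tachikawa. It was known for $f=0$ and for principal $f$.
\end{abstract}

\keywords{Quantum affine $W$-algebra, generalized quasideterminant, Whittaker vector, affine Laumon space, AGT correspondence.}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:1}

In \cite{DSKV18} De Sole, Kac and Valeri attached to a nilpotent element $f$ of a reductive Lie algebra $\mf g$, and to a faithful representation $V$, the Lax operator
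\begin{equation}\label{eq:dskv}
\big|z+F+\pi_{\leq\frac12}U+D\big|_{\Psi,\Pi}\,.
\end{equation}
Here $U$ is the matrix of generators of $U(\mf g)$ and $F$ is the image of $f$. The bars denote a generalized quasideterminant, which eliminates all but the extreme degrees of $V$, and the constant shift $D$ compensates for noncommutativity. They proved that the coefficients of \eqref{eq:dskv} define elements of the finite $W$-algebra. In the present paper we carry this shifted elimination over to vertex algebras, for $\mf g=\mf{gl}_N$, and we apply it to a problem of instanton counting.

Let $N=n_1+\dots+n_\ell$, with positive parts in any order, and let $f$ have Jordan blocks of sizes $n_i$. For $d\in\mb Z_{\geq0}^\ell$ let $\mc P_d$ be the affine Laumon space, i.e. the moduli space of framed parabolic sheaves on $\mb P^1\times\mb P^1$ of type $(n_1,\dots,n_\ell)$ and degree $d$. The equivariant volumes $\int_{\mc P_d}1$ are the coefficients of the instanton partition function of the pure $U(N)$ gauge theory with a surface operator. The AGT conjecture with surface operators states that this partition function is the norm of the Whittaker vector in a Verma module over the quantum affine $W$-algebra $\mc W$ of $(\mf{gl}_N,f)$. It extends the conjectures of \cite{AGT10,Gai13}, and it goes back to Braverman, Feigin, Finkelberg and Rybnikov \cite{BFFR11}. It was made explicit, and tested in low degrees, by Wyllard \cite{Wyl11} and by Kanno and Tachikawa \cite{KT11}.

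The case $f=0$ is a theorem of Braverman \cite{Bra04}. The principal case, $\ell=1$, was proved by Schiffmann and Vasserot \cite{SV13} and by Maulik and Okounkov \cite{MO19}; see also \cite{BFN16}. An analogue for finite $W$-algebras was proved in \cite{BFFR11}. Steps towards the general case were made by Negu\c t \cite{Neg22}, in $K$-theory, and by Creutzig, Diaconescu and Ma \cite{CDM23}, at the level of characters. To our knowledge, the conjecture has remained open for all other $f$.

One obstacle is the lack of explicit generators of $\mc W$. They are known for rectangular $f$ \cite{AM17}, for subregular $f$ \cite{GK20}, and in conformal weights $1$ and $2$ \cite{Ued24}. Our first main theorem (Theorem \ref{thm:main1}) provides, for every $f$, an $\ell\times\ell$ matrix polynomial $L(z)$ whose coefficients freely generate $\mc W$. It is obtained by eliminating one column of the pyramid of $f$ at a time, as was done for finite $W$-algebras in \cite{DSFV20}, cf. \cite{BK06}. The role of $D$ is played by a shift of the level which depends on the column.

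Our second main theorem (Theorem \ref{thm:main2}) proves the conjecture for all $\ell\geq2$ and all $n_1,\dots,n_\ell$. If $Z^{\mc W}_d$ is the norm of the component of depth $d$ of the Whittaker vector, then
\begin{equation}\label{eq:agt-intro}
Z^{\mc W}_d=(-1)^{\sum_id_in_{i+1}}\int_{\mc P_d}1\,.
\end{equation}
Along the way we obtain the determinant formula for the Verma modules over $\mc W$ (Proposition \ref{prop:det}). Note that \cite{BFFR11} also predicts a geometric action of $\mc W$ on intersection cohomology, which would imply \eqref{eq:agt-intro}. We prove the identity directly and do not construct that action.

The proof compares the poles of the two sides as functions of the highest weight. For the Virasoro algebra this method comes from \cite{Zam84,Pog09,FL10,HJS10}, and a pole recursion for $SU(N)$ instantons without surface operator is given in \cite{SB23}. In the Virasoro case one needs the exact value of the residues, which is a delicate theorem \cite{Yan11}. Here we do not have to compute the residues on the $W$-algebra side beyond the simple roots. The operator $L(z)$ gives a bound on the degree of $Z_d^{\mc W}$, and this bound forces all the other residues.

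The base field is $\mb C$. Unless otherwise stated, the shifted level $\kappa$ is transcendental. Both sides of \eqref{eq:agt-intro} are rational in $\kappa$, so this is no restriction.

\section{Review of affine \texorpdfstring{$W$}{W}-algebras}\label{sec:2}

\subsection{Setup and notation}

We index a basis of $\mb C^N$ by the \emph{boxes} $(i,c)$, where $1\leq i\leq\ell$ is the row and $1\leq c\leq n_i$ is the column. Let $p=\max_in_i$ and $S_c=\{i\mid n_i\geq c\}$, so that $S_1\supset\dots\supset S_p$. Set
$$
f=f_2+\dots+f_p\,,\qquad f_c=\sum_{i\in S_c}e_{(i,c),(i,c-1)}\,.
$$
The grading $\deg e_{(i,c),(j,c')}=c'-c$ is an even good grading for $f$, with $\mf g_0=\bigoplus_c\mf{gl}(S_c)$. Let $\mc W$ be the corresponding $W$-algebra \cite{KRW03} for the bilinear form $(\kappa-N)\tr(xy)+\tr x\tr y$. It is the tensor product of $\mc W^{\kappa-N}(\mf{sl}_N,f)$ and a Heisenberg vertex algebra.

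Let $\mc V=\bigotimes_c\mc V_c$, where $\mc V_c$ is the affine vertex algebra with generators $E^c_{ij}$, $i,j\in S_c$, of conformal weight $1$, and with $\lambda$-brackets
$$
[E^c_{ij}\,{}_\lambda\,E^c_{hk}]=\delta_{jh}E^c_{ik}-\delta_{ik}E^c_{hj}
+\lambda\big((\kappa-|S_c|)\delta_{ik}\delta_{jh}+\delta_{ij}\delta_{hk}\big)\,.
$$
We write $\partial$ for the translation operator, and $x[m]=x_{(m+\Delta-1)}$ if $x$ has conformal weight $\Delta$.

\subsection{Screening operators}

For $c\geq2$ consider the $\mc V$-module induced from the $\mf g_0$-module with basis $\phi_i\psi_j=e_{(i,c),(j,c-1)}$, where $i\in S_c$, $j\in S_{c-1}$. Thus $E^c_{ij}\phi_k=\delta_{jk}\phi_i$, $E^{c-1}_{ij}\psi_k=-\delta_{ik}\psi_j$, and $f_c=\sum_{i\in S_c}\phi_i\psi_i$. Let $\partial$ act on this module as the Sugawara operator $L_{-1}$:
\begin{equation}\label{eq:kz}
\kappa\,\partial(\phi_i\psi_j)=\sum_{k\in S_c}E^c_{ik}[-1]\phi_k\psi_j-\sum_{k\in S_{c-1}}E^{c-1}_{kj}[-1]\phi_i\psi_k\,.
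\end{equation}
The \emph{screening operator} $Q_c$ is the residue of the field of $f_c$. By skew-symmetry,
$$
Q_c(x)=\sum_{m\geq0}\frac{(-1)^{m+1}}{m!}\,\partial^m(x_{(m)}f_c)\,,\qquad x\in\mc V\,.
$$
Its kernel is a vertex subalgebra of $\mc V$, containing $\mc V_{c'}$ for $c'\neq c-1,c$.

\begin{theorem}[\cite{KW04}, \cite{Gen17}]\label{thm:known}
\begin{enumerate}[(a)]
\item $\mc W$ is freely generated by elements of conformal weights $n_i-r$, one for each triple $(i,j,r)$ with $1\leq i,j\leq\ell$ and $0\leq r<\min(n_i,n_j)$.
\item The Miura map identifies $\mc W$ with the graded subalgebra $\bigcap_{c\geq2}\Ker Q_c$ of $\mc V$.
\end{enumerate}
\end{theorem}

\subsection{Wakimoto realization}\label{sec:wak}

We recall some facts from \cite[Ch.6]{Fre07}, valid for all $\kappa\neq0$. Each total order $\prec$ on $S_c$ gives a homomorphism, polynomial in $\kappa$, from $\mc V_c$ to a free field algebra. The latter has generators $x_i$ ($i\in S_c$) and $\beta_\alpha,\gamma_\alpha$ ($\alpha=\varepsilon_i-\varepsilon_j$, $i\prec j$), with $[x_i{}_\lambda x_i]=\kappa\lambda$ and $[\beta_\alpha{}_\lambda\gamma_\alpha]=1$. Their conformal weights are $1,1,0$ and their weights are $0,\alpha,-\alpha$.
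\begin{enumerate}[(F1)]
\item $E_{ii}=x_i-\sum_\alpha\alpha(e_{ii}):\!\gamma_\alpha\beta_\alpha\!:$.
\item Let $\deg x_i=\deg\beta_\alpha=1$ and $\deg\gamma_\alpha=0$. Then every $E_{ij}$ has degree at most $1$, and its part of degree $1$ contains no derivatives. For the root vectors $E_\alpha$ and $E_{-\alpha}$ this part is a nonzero multiple of $\beta_\alpha$ and of $\alpha(x)\gamma_\alpha$ respectively, plus terms of order at least $2$ in $\beta,\gamma$.
\item For a dominant integral weight $\nu$, the Fock vector $e^\nu$ generates the irreducible finite dimensional $\mf{gl}(S_c)$-module of highest weight $\nu$, inside $\mb C[\gamma_\alpha[0]]e^\nu$. The Sugawara operator $L_{-1}$ acts on the Fock module as the usual translation operator.
\end{enumerate}

\section{The operator \texorpdfstring{$L(z)$}{L(z)} for the affine \texorpdfstring{$W$}{W}-algebra}\label{sec:3}

\subsection{Definition of $L(z)$}

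Introduce the \emph{shifts} $\eta_c=|S_c|-\kappa$. We define matrices $L^{(c)}(z)$ of size $\ell\times\ell$ over $\mc V[z]$, starting from $L^{(0)}_{ij}=\delta_{ij}$. For $i\notin S_c$ let $L^{(c)}_{ij}=L^{(c-1)}_{ij}$. For $i\in S_c$ let
\begin{equation}\label{eq:L}
L^{(c)}_{ij}=(z+\eta_c\partial)L^{(c-1)}_{ij}+\sum_{k\in S_c}E^c_{ik}L^{(c-1)}_{kj}
-\sum_{k\notin S_c}\big(L^{(c-1)}_{kj}\big)_{(-1)}u^{(c-1)}_{ik}\,,
\end{equation}
where $u^{(c-1)}_{ik}$ is the coefficient of $z^{n_k-1}$ in $L^{(c-1)}_{ik}$. Finally, let $L(z)=L^{(p)}(z)$.

By induction, $L^{(c)}_{ij}-\delta_{ij}z^{\min(n_i,c)}$ has degree less than $\min(n_i,n_j,c)$. Indeed, for $i\in S_c$ and $j\notin S_c$, the last sum in \eqref{eq:L} cancels the term $z^{n_j}u_{ij}^{(c-1)}$ of $zL_{ij}^{(c-1)}$. Hence
$$
L_{ij}(z)=\delta_{ij}z^{n_i}+\sum_{0\leq r<\min(n_i,n_j)}L_{ij}^r\,z^r\,,
$$
where $L_{ij}^r$ has conformal weight $n_i-r$ and weight $\varepsilon_i-\varepsilon_j$.

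\subsection{The symbol of $L(z)$}

Let $\bar L(z)$ be defined by \eqref{eq:L} with commuting variables $E^c_{ij}$ and $\partial=0$. Its coefficients are the symbols of the $L_{ij}^r$ for the PBW filtration.

\begin{remark}
Let $\Lambda_c$ be the matrix $z+E^c$, extended by the identity outside $S_c$. Then $\bar L$ arises from $\Lambda_p\cdots\Lambda_1$ by adding multiples of the rows with small $n_i$ to the rows with larger $n_i$. These operations do not change the $S_p\times S_p$ block of the inverse matrix. So the quasideterminant of $\bar L$ with respect to $S_p$ is, up to sign and transposition, the symbol of the Miura image of \eqref{eq:dskv}.
\end{remark}

\begin{lemma}\label{lem:jac}
At the diagonal point $E^c_{ij}=\delta_{ij}a_{i,c}$, the differential $d\bar L_{ij}(z)$ is the remainder of
\begin{equation}\label{eq:jac}
\sum_{c\leq\min(n_i,n_j)}dE^c_{ij}\prod_{c<c'\leq n_i}(z+a_{i,c'})\prod_{c'<c}(z+a_{j,c'})
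\end{equation}
modulo $\prod_{c\leq n_j}(z+a_{j,c})$. The linear map $dE\mapsto d\bar L$ is bijective if parameters in different columns are different.
\end{lemma}
\begin{proof}
Formula \eqref{eq:jac} follows by linearizing \eqref{eq:L}. Evaluating it at $z=-a_{j,1},-a_{j,2},\dots$, we get a triangular system for the $dE_{ij}^c$ with nonzero diagonal entries.
\end{proof}

\subsection{Two adjacent columns}\label{sec:two}

Fix $c\geq2$, and write $A=E^c$, $B=E^{c-1}$, $S=S_c$, $S'=S_{c-1}$, $R=S'\setminus S$.

\begin{lemma}\label{lem:two}
For every $\kappa\neq0$, the kernel of $Q_c$ contains $B_{kj}$ $(k\in R,\ j\in S')$, $A_{ij}+B_{ij}$ $(i,j\in S)$, and
$$
C_{ij}=\sum_{k\in S}A_{ik}B_{kj}+\eta_c\,\partial B_{ij}-\sum_{k\in R}(B_{kj})_{(-1)}B_{ik}\qquad(i\in S,\ j\in S')\,.
$$
\end{lemma}
\begin{proof}
The nonnegative modes of the first two families kill $f_c$. Next, for $i,k\in S$ we have $A_{ik}[0]f_c=\phi_i\psi_k$ and $B_{ij}[0]f_c=-\phi_i\psi_j$. Therefore $(C_{ij})_{(1)}f_c=(\eta_c-|S|)\phi_i\psi_j=-\kappa\phi_i\psi_j$. By \eqref{eq:kz},
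$$
(C_{ij})_{(0)}f_c=-\sum_{k\in S}A_{ik}[-1]\phi_k\psi_j+\sum_{k\in S'}B_{kj}[-1]\phi_i\psi_k=-\kappa\,\partial(\phi_i\psi_j)\,.
$$
The higher modes kill $f_c$, so $Q_c(C_{ij})=0$.
\end{proof}

For $p=2$ the elements in Lemma \ref{lem:two} are exactly the coefficients $L_{ij}^r$.

\subsection{The first Main Theorem}

\begin{theorem}\label{thm:main1}
For every $\kappa\neq0$ the coefficients $L_{ij}^r$ are killed by all the screening operators. For transcendental $\kappa$ they freely generate $\mc W$.
\end{theorem}
\begin{proof}
The matrix $L$ is built from $L^{(c)}$ and the currents of the later columns by vertex algebra operations. So it suffices to show that $Q_c$ kills $L^{(c)}$. Use the notation of Section \ref{sec:two}, and let $L'=L^{(c-1)}$, $L''=L^{(c-2)}$, $\mc V''=\bigotimes_{c'\leq c-2}\mc V_{c'}$. Sums over $y$ run over $S'$. For $k\in S'$ we have $L'_{kj}=Y_{kj}+\sum_yB_{ky}L''_{yj}$, where
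$$
Y_{kj}=(z+\eta_{c-1}\partial)L''_{kj}-K_{kj}\,,\qquad
K_{kj}=\sum_{h\notin S'}(L''_{hj})_{(-1)}u^{(c-2)}_{kh}
$$
lie in $\mc V''[z]$. In particular, $Q_c$ kills $L^{(c)}_{kj}=L'_{kj}$ for all $k\notin S$.

Let $i\in S$. Modulo $\mc V''$, the element $u_{ik}^{(c-1)}$ equals $B_{ik}$ if $k\in R$, and $\sum_yB_{iy}u^{(c-2)}_{yk}$ if $k\notin S'$. Hence, modulo $\Ker Q_c$,
\begin{equation}\label{eq:key}
L^{(c)}_{ij}\equiv(z+\eta_c\partial)\sum_yB_{iy}L''_{yj}+\sum_{k\in S}A_{ik}L'_{kj}
-\sum_{k\in R}(L'_{kj})_{(-1)}B_{ik}-\sum_yB_{iy}K_{yj}\,.
\end{equation}
Since $B$ commutes with $\mc V''$, we have, modulo $\mc V''[z]$,
$$
(L'_{kj})_{(-1)}B_{ik}\equiv B_{ik}Y_{kj}+\sum_y\big((B_{ky})_{(-1)}B_{ik}\big)L''_{yj}
+\sum_y(\delta_{yi}B_{kk}-B_{iy})\,\partial L''_{yj}\,.
$$
Substitute this in \eqref{eq:key}. The terms with $B_{kk}$ lie in $\Ker Q_c$, and the coefficient of $B_{iy}\partial L''_{yj}$ becomes $\eta_c+|R|=\eta_{c-1}$. This is where the shift is used. We get
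$$
L^{(c)}_{ij}\equiv\sum_{k\in S}(A_{ik}+B_{ik})Y_{kj}+\sum_yC_{iy}L''_{yj}\,,
$$
which lies in $\Ker Q_c$ by Lemma \ref{lem:two}.

By Lemma \ref{lem:jac}, the symbols of the $L_{ij}^r$ define a generically \'etale map. Hence they are algebraically independent, together with all their derivatives. So the ordered monomials in the $\partial^mL_{ij}^r$ are linearly independent. By Theorem \ref{thm:known} they lie in $\mc W$, and in each conformal weight their number is the dimension of $\mc W$.
\end{proof}

\section{Whittaker vectors and instantons}\label{sec:4}

\subsection{Setup and notation}

Let $\mc A=\mb C[a_{i,c}]$ be the polynomial ring with one variable for each box. The group $\mf S=\prod_i\mf S_{n_i}$ permutes the variables within each row. We extend the rows periodically to all $i\in\mb Z$:
$$
n_{i+\ell}=n_i\,,\qquad a_{i+\ell,c}=a_{i,c}-\kappa\,,\qquad\varepsilon_{i+\ell}=\varepsilon_i-\delta\,.
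$$
The boxes $(i+m\ell,c)$ are the \emph{translates} of $(i,c)$. Let $\alpha_i=\varepsilon_i-\varepsilon_{i+1}$. We identify $d\in\mb Z^\ell$ with $\sum_{i=1}^\ell d_i\alpha_i$, we write $|d|=\sum d_i$, and we order $\mb Z^\ell$ componentwise.

Define $W_{ij}^r$, for $i,j\in\mb Z$, by $W^r_{i,j+m\ell}=L_{ij}^r[m]$ for $1\leq i,j\leq\ell$, and $W^r_{i+\ell,j+\ell}=W_{ij}^r$. This mode has weight $\varepsilon_i-\varepsilon_j$. It is \emph{raising} if $i<j$ and \emph{lowering} if $i>j$, and its \emph{spin} is $n_i-r$. A \emph{highest weight vector} is a nonzero vector killed by the raising modes, on which the $W_{ii}^r$ act by scalars.

Define weights $\lambda_c=(\lambda_{i,c})_{i\in S_c}$ by
\begin{equation}\label{eq:a}
a_{i,c}=\lambda_{i,c}+\#\{k\in S_c\mid k>i\}-(\eta_2+\dots+\eta_c)\,.
\end{equation}
A \emph{model} is a $\mc V$-module $F=\bigotimes_cF_c$ over $\mc A$, where each $F_c$ is a Verma module or a Wakimoto module of top weight $\lambda_c$. By a Wakimoto module we mean a free field module, for some order $\prec$, generated by a vector which is killed by all modes of weight $\varepsilon_i-\varepsilon_j$ with $i<j$ in $\mb Z$, and on which the $x_i[0]$ act by scalars. By (F1), its top weight is
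\begin{equation}\label{eq:top}
\lambda_c=x[0]+\sum_{i\prec j,\ i>j}(\varepsilon_i-\varepsilon_j)\,.
\end{equation}
Let $v$ be the top vector of $F$, and $v^*$ the dual functional. We have $F=\bigoplus_{d\geq0}F[d]$, where $F[d]$ has weight $-d$ relative to $v$. We call $d$ the \emph{depth}. The $\mc A$-module $F[d]$ is free of rank $P(d)$, where
$$
\sum_dP(d)t^d=\prod_{1\leq i\leq\ell,\ j>i}\big(1-t^{\varepsilon_i-\varepsilon_j}\big)^{-\min(n_i,n_j)}\,.
$$
We say that a highest weight vector has \emph{parameter} $a$ if it has the same eigenvalues as $v$ in the specialization $F(a)$.

\begin{lemma}\label{lem:pbw}
A product of modes of total spin $\Delta$, applied to a highest weight vector, is a linear combination of ordered monomials in the lowering modes, of spin at most $\Delta$, applied to that vector. The coefficients are universal polynomials in the eigenvalues. Permuting the factors changes the result by monomials of spin less than $\Delta$.
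\end{lemma}
\begin{proof}
By Theorem \ref{thm:main1} and the commutator formula, the commutator of two modes acts on a given vector as a finite sum of products of smaller total spin. Modulo such terms we can move the raising and zero modes to the right, and order the others. The claim follows by induction on $\Delta$.
\end{proof}

There are $P(d)$ ordered lowering monomials $\mu$ of depth $d$, and as many raising monomials $\mu'$. Let $X_d$ be the matrix whose columns are the vectors $\mu v\in F[d]$. Let $X'_d$ be the matrix whose rows are the functionals $v^*\mu'$. The \emph{Gram matrix}
$$
G_d=X'_dX_d=\big(v^*\mu'\mu v\big)
$$
has entries in $\mc A$ and does not depend on the model.

\begin{lemma}\label{lem:sym}
The eigenvalues of the $W^r_{ii}$ on $v$ generate $\mc A^{\mf S}$. In particular, $G_d$ is $\mf S$-invariant, and the parameter of a highest weight vector is unique up to $\mf S$.
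\end{lemma}
\begin{proof}
Fix $c\geq2$. By Theorem \ref{thm:main1} for two columns, $\Ker Q_c$ is generated by the elements of Lemma \ref{lem:two} and by the other columns. By Lemma \ref{lem:pbw} for two columns, the top matrix coefficients of $\mc W$ therefore depend on $\lambda_{c-1},\lambda_c$ only through the eigenvalues of $B_{kk}[0]$ ($k\in R$), $(A_{ii}+B_{ii})[0]$ and $C_{ii}[0]$. The last one is
$$
\lambda_{i,c-1}(\lambda_{i,c}-\eta_c)-\sum_{k\in R,\ k>i}(\lambda_{i,c-1}-\lambda_{k,c-1})\,.
$$
By \eqref{eq:a}, all three are invariant under $a_{i,c-1}\leftrightarrow a_{i,c}$. So the eigenvalues of the $W_{ii}^r$ are $\mf S$-invariant. Their leading terms are the coefficients of $\prod_c(z+a_{i,c})$, which generate $\mc A^{\mf S}$.
\end{proof}

\subsection{The Whittaker vector exists}

From now on $\ell\geq2$. For $j>i$, the spin of $W^r_{ji}$ is at most $n_{i+1}+\dots+n_j$, with equality only for $j=i+1$ and $r=0$. Hence there is a unique ordered lowering monomial of depth $d$ and maximal spin, and similarly for raising monomials. They are
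$$
\mu_d=\prod_i(W^0_{i+1,i})^{d_i}\,,\qquad \mu'_d=\prod_i(W^0_{i,i+1})^{d_i}\,,
$$
of spins $\sum_id_in_{i+1}$ and $\sum_id_in_i$. The degree of a rational function of $a$ is the total degree of its numerator minus that of its denominator. Let $N_{ij}=n_in_j$ if $i\not\equiv j\bmod\ell$, and $N_{ij}=n_i(n_i-1)$ otherwise.

\begin{proposition}\label{prop:deg}
The matrices $X_d$, $X'_d$, $G_d$ are invertible over $\mb C(a)$, and
\begin{align}
\deg\det G_d&=\sum_{1\leq i\leq\ell,\ j>i}\ \sum_{m\geq1}N_{ij}\,P\big(d-m(\varepsilon_i-\varepsilon_j)\big)\,,\label{eq:degdet}\\
\deg\,(G_d^{-1})_{\mu_d,\mu'_d}&\leq-\sum_id_i(n_i+n_{i+1}-1)\,.\label{eq:degZ}
\end{align}
\end{proposition}
\begin{proof}
Take for every $F_c$ the Wakimoto module for the standard order. Then $F$ is a polynomial ring over $\mc A$ in the creation modes, and its graded dual is a polynomial ring in the annihilation modes. The monomial bases $\{\nu\}$ and $\{\nu^*\}$ are dual up to nonzero constants, where $*$ exchanges $\beta$ and $\gamma$.

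Give the modes the degrees in (F2), and let $\deg a_{i,c}=1$. An annihilation mode acts on $F$ by differentiation, so it changes the degree by less than its own degree. Hence a mode $W_{ij}^r$ of spin $\Delta$ raises the degree by at most $\Delta$. Its part of degree $\Delta$ is the multiplication by the polynomial obtained from $\bar L$, (F1) and (F2) by dropping the annihilation modes. For a lowering mode this polynomial has no constant term in the creation modes. By Lemma \ref{lem:jac} and (F2), the linear terms of these polynomials form a basis of the span of the creation modes over $\mb C(a)$.

It follows that $\deg(X_d)_{\nu\mu}\leq\spin\mu-\deg\nu$. Moreover, the matrix formed by the parts of exactly these degrees is block triangular with respect to the number of factors, with invertible diagonal blocks. Therefore $X_d$ is invertible, and
$$
\deg\det X_d=\sum_\mu\spin\mu-\sum_\nu\deg\nu\,,\qquad\deg(X_d^{-1})_{\mu\nu}\leq\deg\nu-\spin\mu\,.
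$$
The same holds for $X'_d$, with $\mu'$ and $\nu^*$.

In $\deg\nu+\deg\nu^*$, each factor $\beta$ or $\gamma$ of $\nu$ counts once, and each factor $x$ counts twice. A creation mode of $x$ contributes at least $\ell\geq2$ to $|d|$. Hence $\deg\nu+\deg\nu^*\leq|d|$, and \eqref{eq:degZ} follows from $G_d^{-1}=X_d^{-1}(X'_d)^{-1}$.

Finally, a given mode of depth $\varepsilon_i-\varepsilon_j$ occurs $\sum_{m\geq1}P(d-m(\varepsilon_i-\varepsilon_j))$ times in the monomials of depth $d$. So \eqref{eq:degdet} follows from the identities
$$
\sum_{0\leq r<\min(n_i,n_j)}(n_i+n_j-2r-1)=n_in_j\,,\qquad\sum_{0\leq r<n_i}(2n_i-2r-2)=n_i(n_i-1)\,.
$$
\end{proof}

By Lemma \ref{lem:pbw} and Proposition \ref{prop:deg}, the vectors $\mu v$ form an $\mc A$-basis of a $\mc W$-submodule $M\subset F$. Its specializations $M(a)$ are the \emph{Verma modules}. Every module generated by a highest weight vector with parameter $a$ is a quotient of $M(a)$.

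Let $\chi$ be the functional on $M$ which takes, in depth $d$, the coefficient of $\mu_dv$. By Lemma \ref{lem:pbw} and the maximality of the spin of $\mu_d$,
\begin{equation}\label{eq:chi}
\chi\circ W_{ji}^r=\delta_{j,i+1}\delta_{r,0}\,\chi\qquad(j>i)\,.
\end{equation}
The same construction applies to the raising modes. Since $G_d$ is invertible, it gives a unique series $w=\sum_dw_d$, with $w_d\in M[d]\otimes\mb C(a)$ and $w_0=v$, such that
\begin{equation}\label{eq:w}
W_{ij}^r\,w=\delta_{j,i+1}\delta_{r,0}\,w\qquad(j>i)\,.
\end{equation}

\begin{definition}
We call $w$ the \emph{Whittaker vector}. Its \emph{norm} in depth $d$ is
$Z_d^{\mc W}=\chi(w_d)=(G_d^{-1})_{\mu_d,\mu'_d}$.
\end{definition}

\begin{remark}
The filtration of $M$ by spin is the same for all choices of homogeneous free generators of $\mc W$. So another choice only multiplies $Z^{\mc W}_d$ by $\prod_ic_i^{d_i}$, for some nonzero constants $c_i$.
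\end{remark}

\subsection{The instanton partition function}

We recall the localization formula for $\mc P_d$, see \cite{FFNR11,FR14,KT11}. A torus fixed point is a tuple $\pi=(\pi^s)$ of Young diagrams, one for each box $s$, with equal diagrams for translates. If $s$ is in row $i$, the cell $(x,y)\in\pi^s\subset\mb Z_{\geq0}^2$ has \emph{color} $i+y\in\mb Z$ and \emph{value} $a_s-x$. We write $\pi\vdash d$ if there are $d_i$ cells of color $i$ for each $i$.

Let $V_i=\sum e^\varphi$, summed over the values $\varphi$ of the cells of color $i$. Let $U_i=\sum_ce^{a_{i,c}}$, and let $q$ be the formal exponential $e^{-1}$. The character of the tangent space at $\pi$ is
\begin{equation}\label{eq:T}
T_\pi=\sum_{i=1}^\ell\Big(U_iV_i^*+qV_iU_{i+1}^*-(1-q)V_iV_i^*+(1-q)V_iV_{i+1}^*\Big)\,,
\end{equation}
where $*$ changes the signs of the exponents. It is a sum of $\sum_id_i(n_i+n_{i+1})$ exponentials $e^\tau$ with $\tau\neq0$. Let $\Eu(\pi)$ be the product of these $\tau$. Then
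$$
\int_{\mc P_d}1=\sum_{\pi\vdash d}\frac1{\Eu(\pi)}\,.
$$
Here the rotation parameters are normalized, by homogeneity, to $(\epsilon_1,\epsilon_2)=(-1,\kappa)$.

\subsection{The second Main Theorem}

\begin{theorem}\label{thm:main2}
Let $\ell\geq2$ and let $n_1,\dots,n_\ell$ be arbitrary positive integers. For all $d\geq0$,
$$
Z_d^{\mc W}=Z_d^{\mathrm{inst}}:=(-1)^{\sum_id_in_{i+1}}\int_{\mc P_d}1\,.
$$
\end{theorem}

\section{Proof of Theorem \ref{thm:main2}}\label{sec:5}

The theorem will be deduced in Section \ref{sec:end} from the Main Lemma \ref{lem:main}. That lemma lists properties shared by the two sides, and it is proved in Sections \ref{sec:step1}--\ref{sec:step4}.

\subsection{Preliminaries: resonances}

Let $s,t$ be boxes in rows $i<j$ which are not translates of each other, and let $m\geq1$. The hyperplane $H$ with equation
$$
h=a_s-a_t-m=0
$$
is called a \emph{resonance}, of depth $e=m(\varepsilon_i-\varepsilon_j)$. Since $\kappa$ is irrational, $H$ determines $(s,t,m)$ up to simultaneous translation. There are $N_{ij}$ resonances with given $(i,j,m)$.

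For $a\in H$, let $a^H$ be obtained by replacing $a_s$ by $a_s-m$ and $a_t$ by $a_t+m$, and likewise for their translates. For a function $Z$ with at most a simple pole along $H$, let $\Res_HZ=(hZ)|_H$.

A \emph{twin} of $H$ is a resonance $(s',t,m)$ or $(s,t',m)$, where $s'\neq s$ is in row $i$, or $t'\neq t$ is in row $j$. The number of twins is $n_i+n_j-2$ if $i\not\equiv j\bmod\ell$, and $2n_i-4$ otherwise.

\begin{lemma}\label{lem:res}
\begin{enumerate}[(a)]
\item For generic $a\in H$, the point $a^H$ lies on no resonance.
\item Let $H'\neq H$ be a resonance of the same depth $e$ which meets $H$, and let $a$ be a generic point of $H\cap H'$. Then $a$ lies on no third resonance of depth $\leq e$. If moreover $a^H$ and $a^{H'}$ are $\mf S$-conjugate, then $H'$ is a twin of $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Up to translation, $s,t$ is the only pair of boxes whose parameters at $a^H$ differ by an integer, and this integer has the wrong sign. This proves (a).

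For (b), attach to each box the point formed by its row and its parameter. Passing from $a$ to $a^H$ replaces the points of $s,t$ by two different points. So, if $a^H$ and $a^{H'}$ are conjugate, the boxes of $H$ and of $H'$ have the same points, up to translation.

If $H$ and $H'$ have no box in common up to translation, this is impossible, and there is no third resonance through $a$. They cannot have both boxes in common, since they would be parallel. So assume that they share exactly one box. Let $b,b'$ be their differences of rows, so that $mb=m'b'=|e|$. The two unshared boxes differ either by $\pm(m+m',b+b')$ or by $\pm(m-m',b-b')$. In the first case they give a resonance whose depth is not $\leq e$. In the second case $(m-m')(b-b')\leq0$, so they give no resonance. Their points coincide only in the second case, with $m=m'$ and $b=b'$, and then $H'$ is a twin.
\end{proof}

\subsection{Statement of the Main Lemma}

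\begin{lemma}\label{lem:main}
Both families $Z=Z^{\mc W}$ and $Z=Z^{\mathrm{inst}}$ have the following properties.
\begin{enumerate}[(a)]
\item $Z_0=1$, each $Z_d$ is $\mf S$-invariant, and $\deg Z_d\leq-\sum_id_i(n_i+n_{i+1}-1)$.
\item The poles of $Z_d$ are simple and lie on the resonances $H$ of depth $e\leq d$. Moreover,
$$
\Res_HZ_d=(\Res_HZ_e)\,Z_{d-e}(a^H)\,.
$$
\item If $H'\neq H$ has the same depth $e$, meets $H$, and is not a twin of $H$, then $\Res_HZ_e$ is regular at the generic point of $H\cap H'$.
\item Let $1\leq i,j\leq\ell$ and $j\equiv i+1$. The leading homogeneous part of $Z_{\alpha_i}$, of degree $1-n_i-n_j$, has residue
$$
\prod_{c>1}(a_{i,c}-a_{i,1})^{-1}\prod_{c>1}(a_{j,c}-a_{j,1})^{-1}
$$
along $a_{i,1}-a_{j,1}=0$.
\end{enumerate}
\end{lemma}

\subsection{Step 1: singular vectors and the determinant formula}\label{sec:step1}

\begin{lemma}\label{lem:sing}
Let $H$ be a resonance of depth $e$. After replacing $H$ by an $\mf S$-conjugate, there is a model $F$ such that, for all $a\in H$, the space $F(a)[e]$ contains a highest weight vector with parameter $a^H$.
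\end{lemma}
\begin{proof}
Suppose first that $i\not\equiv j$. Move $s$ and $t$ to the first column, and let $F_1$ be the Verma module. By \eqref{eq:a}, $h=0$ is the Kac--Kazhdan equation for the real root $\varepsilon_i-\varepsilon_j$ and the integer $m$. So $F_1$ has a singular vector of depth $e$ \cite{KK79}, and its product with the top vectors of the other columns is as required.

Now let $j=i+u\ell$, with $1\leq i\leq\ell$. We may take $s=(i,c)$ and $t=(j,c-1)$. We use the screening construction of \cite{TK86}. Let $F_c$ be the Wakimoto module for an order in which $i$ is first, and $F_{c-1}$ the one for an order in which $i$ is last. Let $\xi$ be the field $x_i$ of column $c$ minus the field $x_i$ of column $c-1$. By \eqref{eq:a} and \eqref{eq:top},
$$
\xi[0]=a_{i,c}-a_{i,c-1}+1-\kappa\,,
$$
which equals $1-m-(u+1)\kappa$ on $F(a^H)$.

Assume for a moment that $\theta=1/\kappa$ is a positive integer. By (F3), the vector $f_c$ is realized by the product of a polynomial in the fields $\gamma$, with constant term $1$, and of the vertex operator $\exp(\theta\int\xi)$. The latter has norm $2\theta$, it raises $a_{i,c}$ by $1$ and it lowers $a_{i,c-1}$ by $1$. All exponents are integers, so the residue $Q$ of this field is well defined. By Theorem \ref{thm:main1}, it commutes with the modes of $L(z)$.

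Apply $Q^m:F(a^H)\to F(a)$ to the top vector, and set the creation modes of $\gamma$ to zero. Up to sign, the result is the constant term of
$$
\prod_{k\neq k'}\Big(1-\frac{\zeta_k}{\zeta_{k'}}\Big)^{\theta}\prod_{k=1}^m\zeta_k^{-u}\,\Gamma(\zeta_k)\,v\,,\qquad
\Gamma(\zeta)=\exp\Big(\theta\sum_{n>0}\xi[-n]\frac{\zeta^n}n\Big)\,.
$$
Specialize the variables $\xi[-n]$ so that $\Gamma(\zeta)=1+\zeta^u$. What remains is the constant term of the first product. It is positive, since that product is nonnegative and nonzero on the torus $|\zeta_k|=1$. So we have found the required vector, in depth $mu\delta=e$.

The existence of such a vector means that a homogeneous linear system, with coefficients polynomial in $(\kappa,a)$, has a nonzero solution. This is a closed condition, and the points with $1/\kappa\in\mb Z_{>0}$ are Zariski dense in $\{(\kappa,a)\mid h=0\}$.
\end{proof}

\begin{proposition}\label{prop:det}
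Up to a nonzero constant,
$$
\det G_d=\prod_Hh^{P(d-e)}\,,
$$
where $H$ runs over the resonances, and $h$, $e$ are the equation and the depth of $H$. At the generic point $a$ of $H$, the submodule $\mc K=\bigoplus_d\Ker G_d(a)$ of $M(a)$ is isomorphic to $M(a^H)$, with top vector in depth $e$.
\end{proposition}
\begin{proof}
We argue by induction on $|d|$. By Lemma \ref{lem:sym} we may assume that $H$ and $F$ are as in Lemma \ref{lem:sing}. Let $a\in H$ be generic. By Lemma \ref{lem:res}(a) and induction, $G_{d-e}(a^H)$ is invertible. So the vector of Lemma \ref{lem:sing} generates a submodule of dimension $P(d-e)$ in depth $d$. This submodule is zero in depth $0$, hence it is killed by $X'_d$. Thus $G_d(a)$ has corank at least $P(d-e)$, and $h^{P(d-e)}$ divides $\det G_d$. By \eqref{eq:degdet} these factors exhaust the degree. This proves the formula, and it shows that the corank is exactly $P(d-e)$.

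In particular, $\mc K[e]$ is spanned by a highest weight vector, and $\Ker X_e'$ is spanned by the vector of Lemma \ref{lem:sing}. The map $X_e$ induces an isomorphism $M(a)[e]/\mc K[e]\simeq F(a)[e]/\Ker X'_e$, compatible with the $W_{kk}^r$. The traces of $W_{kk}^r$ on $M[e]$ and $F[e]$ agree, because $X_e$ is invertible over $\mb C(a)$. So the two highest weight vectors have the same eigenvalues. Since all $G_d(a^H)$ are invertible, $\mc K[e]$ generates a copy of $M(a^H)$. By dimension, this is all of $\mc K$.
\end{proof}

\subsection{Step 2: proof of the Main Lemma for $Z^{\mc W}$}

Claim (a) follows from Lemma \ref{lem:sym} and \eqref{eq:degZ}.

By Proposition \ref{prop:det}, the order of $\det G_d$ along $H$ equals the generic corank of $G_d$ on $H$. So the elementary divisors of $G_d$ along $H$ are $1$ and $h$, and $G_d^{-1}$ has at most a simple pole. The series $\bar w=\Res_Hw$ satisfies \eqref{eq:w}. Its components lie in $\mc K$, because $G_dw_d$ is constant. Hence $\bar w$ is a multiple of the Whittaker vector of $\mc K\simeq M(a^H)$. Likewise, the restriction of $\chi$ to $\mc K$ satisfies \eqref{eq:chi}, so it is a multiple of the functional $\chi$ of $M(a^H)$. Therefore $\chi(\bar w_d)=\chi(\bar w_e)Z^{\mc W}_{d-e}(a^H)$, which is (b).

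For (c), let $\mc O$ be the local ring at the generic point $a$ of $H\cap H'$. Its maximal ideal is $(h,h')$. By Lemma \ref{lem:res}(b) and Proposition \ref{prop:det}, $\det G_e$ is $hh'$ times a unit. The existence of a highest weight vector in $M(a)[e]$ with parameter $a^H$ is a closed condition on $H$, so it holds at $a$. The same is true for $H'$. By Lemmas \ref{lem:sym} and \ref{lem:res}(b), these two vectors have different eigenvalues. Hence $G_e(a)$ has corank at least $2$, and the entries of the adjugate of $G_e$ lie in $(h,h')$. So $Z^{\mc W}_e\in h^{-1}\mc O+(h')^{-1}\mc O$, which proves (c).

In depth $\alpha_i$ there is one creation mode for each column $c\leq\min(n_i,n_j)$. The pairing of the corresponding modes of $E^c_{ij}$ and $E^c_{ji}$ has leading term $a_{i,c}-a_{j,c}$. By the proof of Proposition \ref{prop:deg}, the leading part of $Z^{\mc W}_{\alpha_i}$ is therefore
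$$
\sum_c\frac{y'_c\,y_c}{a_{i,c}-a_{j,c}}\,,
$$
where $dE^c_{ij}=y'_c$ solves $d\bar L_{ij}(z)=1$, and $dE_{ji}^c=y_c$ solves $d\bar L_{ji}(z)=1$. By Lemma \ref{lem:jac}, all $y_c,y'_c$ are regular along $a_{i,1}=a_{j,1}$. Setting $z=-a_{j,1}$ in \eqref{eq:jac}, we find $y'_1=\prod_{c>1}(a_{i,c}-a_{j,1})^{-1}$. Similarly $y_1=\prod_{c>1}(a_{j,c}-a_{i,1})^{-1}$. This proves (d).

\subsection{Step 3: the Dyson--Schwinger equations}

We turn to the instanton side. Let $\Lambda_d$ be the ring of polynomials over $\mc A$ in $d_i$ variables $\varphi$ of each color $i=1,\dots,\ell$, symmetric in each color. The variables of color $i+\ell$ are those of color $i$, minus $\kappa$. Define an $\mc A$-linear map
$$
I_d:\Lambda_d\to\mb C(a)\,,\qquad I_d(g)=\sum_{\pi\vdash d}\frac{g(\pi)}{\Eu(\pi)}\,,
$$
where $g(\pi)$ is $g$ evaluated on the values of the cells. Let $D_i(z)=\prod(z-\varphi)$, over the variables of color $i$. Let $P_i(z)=\prod_c(z-a_{i,c})$, and
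\begin{equation}\label{eq:Y}
\mc Y_i(z)=P_i(z)\,\frac{D_i(z+1)\,D_{i-1}(z)}{D_i(z)\,D_{i-1}(z+1)}\ \in\Lambda_d((z^{-1}))\,.
\end{equation}
The next lemma is a form of the equations of Nekrasov \cite{Nek16}.

\begin{lemma}\label{lem:ds}
For $g\in\Lambda_d$, let $g_z\in\Lambda_{d-\alpha_i}[z]$ be obtained by setting one variable of color $i$ equal to $z$. Then
\begin{equation}\label{eq:ds}
I_d\big(g\,\mc Y_{i+1}(z-1)\big)+(-1)^{n_i}I_{d-\alpha_i}\big(g_z/\mc Y_i(z)\big)
\end{equation}
is a polynomial in $z$. The second term is omitted if $d_i=0$.
\end{lemma}
\begin{proof}
At a fixed point $\pi$, the divisor of $\mc Y_i$ is encoded by $\mc E_i(\pi)=U_i-(1-q)(V_i-V_{i-1})$. So the zeros of $\mc Y^\pi_i(z)$ are the values of the addable cells of color $i$. The poles of $\mc Y^\pi_{i+1}(z-1)$ are the values of the removable cells of color $i$. All of them are simple. Let $\pi'$ be obtained from $\pi$ by adding a cell of color $i$ and value $\varphi$, together with its translates. Since $\ell\geq2$, formula \eqref{eq:T} gives
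$$
T_{\pi'}-T_\pi=\big(e^{-\varphi}\mc E_i(\pi)-1\big)+\big(qe^\varphi\mc E_{i+1}(\pi')^*+1\big)\,.
$$
Consequently
$$
\frac{\Eu(\pi')}{\Eu(\pi)}=(-1)^{n_i-1}\,\frac{d\mc Y_i^\pi}{dz}(\varphi)\,\Res_{z=\varphi}\mc Y^{\pi'}_{i+1}(z-1)\,.
$$
This says that the poles of \eqref{eq:ds} cancel in pairs.
\end{proof}

Let $J_d\subset\Lambda_d$ be the ideal generated by the coefficients of the negative powers of $z$ in all the $\mc Y_i(z)$. By Lemma \ref{lem:ds}, every value of $I_d$ on $J_d$ is a sum of values of the maps $I_{d-\alpha_i}$.

For a resonance $H=(s,t,m)$, with rows $i<j$, let $\pi_H\vdash e$ be the fixed point where $\pi^s$ is the rectangle $0\leq x<m$, $0\leq y<j-i$, and the diagrams of the boxes which are not translates of $s$ are empty. On $H$, the functions $\mc Y^{\pi_H}_k$ are the polynomials $P_k$ for the parameter $a^H$.

\begin{lemma}\label{lem:J}
Let $\mc O$ be the local ring of $\mc A$ along an irreducible hypersurface $H$, and let $d\neq0$. Then $\mc B=\mc O\otimes_{\mc A}\Lambda_d/J_d$ is zero, unless $H$ is a resonance of depth $d$. In that case, evaluation at $\pi_H$ is an isomorphism $\mc B\simeq\mc O/(h)$.
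\end{lemma}
\begin{proof}
Consider a point of $\mc B$ with values in an algebraically closed field, so that all $\mc Y_k$ are polynomials. Fix a coset $\varphi_0+\mb Z$ in this field. Record a root $\varphi_0-x$ in color $k$ by the monomial $\mathsf x^x\mathsf y^k$. The roots of all the $P_k$, $D_k$, $\mc Y_k$ in this coset give Laurent polynomials $\mathsf P,\mathsf D,\mathsf Y$ with nonnegative integer coefficients. They are finite sums because $\kappa$ is irrational. By \eqref{eq:Y},
$$
\mathsf Y=\mathsf P-(1-\mathsf x)(1-\mathsf y)\mathsf D\,.
$$
Thus $\mathsf Y$ and $\mathsf P$ agree for $\mathsf x=1$, and also for $\mathsf y=1$.

The point $a$ has codimension at most $1$. So $\mathsf P$ has at most two terms, and it has two for at most one coset up to translation. Hence $\mathsf D=0$, unless
$$
\mathsf P=\mathsf x^{x_1}\mathsf y^{i}+\mathsf x^{x_2}\mathsf y^{j}\,,\qquad
\mathsf D=\frac{(\mathsf x^{x_1}-\mathsf x^{x_2})(\mathsf y^{i}-\mathsf y^{j})}{(1-\mathsf x)(1-\mathsf y)}\,.
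$$
This $\mathsf D$ is nonzero and nonnegative exactly when $(x_2-x_1)(j-i)>0$. Therefore $\mc B$ has no points, unless $H$ is a resonance of depth $d$. In that case its only point is $\pi_H$, over the generic point of $H$. So $\mc B$ is a local Artinian ring.

By Hensel's lemma, each monic polynomial $D$ over $\mc B$ has a canonical factor $D^\circ$, which collects the roots reducing to $a_s+\mb Z$. Equation \eqref{eq:Y} holds for these factors. We have $D_k^\circ=1$ unless $i\leq k<j$, in which case $\deg D_k^\circ=m$.

For $k=i$ the equation reads $\mc Y_i^\circ/(z-a_s)=D_i^\circ(z+1)/D_i^\circ(z)$. It forces $\mc Y_i^\circ=z-a_s+m$, and then $D_i^\circ=\prod_{0\leq x<m}(z-a_s+x)$. For $i<k<j$ it gives $D_k^\circ=D_{k-1}^\circ$. For $k=j$ it gives
$$
(z-a_s+m)\,\mc Y_j^\circ=(z-a_s)(z-a_t)\,.
$$
Setting $z=a_s-m$, we get $h=0$ in $\mc B$. By periodicity, the $D_k^\circ$ determine the $D_k$, whose coefficients generate $\mc B$ over $\mc O$. Hence $\mc B=\mc O/(h)$.
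\end{proof}

\subsection{Step 4: proof of the Main Lemma for $Z^{\mathrm{inst}}$}\label{sec:step4}

The $\mf S$-invariance is clear. The exponents in \eqref{eq:T} which do not depend on $a$ come from the terms whose two factors belong to translates of the same box $s$. If $s$ is in row $i$, their number is the number of cells of $\pi^s$ of color congruent to $i$ or $i-1$ modulo $\ell$. As $\ell\geq2$, there are at most $|d|$ such exponents in all. This proves (a).

By Lemmas \ref{lem:ds} and \ref{lem:J} and induction on $|d|$, all $I_d$ are regular along every hypersurface which is not a resonance. Let $H$ be a resonance of depth $e$. In the same way, $I_d$ is regular along $H$ unless $d\geq e$. The map $I_e$ is regular on $\mc O\otimes J_e$, and this ideal contains $h$. So $I_e$ has at most a simple pole, and by Lemma \ref{lem:J}
\begin{equation}\label{eq:rho}
\Res_HI_e(g)=\rho_H\,g(\pi_H)\,,\qquad\text{where }\rho_H=\Res_HI_e(1)\,.
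\end{equation}
By induction again, every $I_d$ has at most a simple pole along $H$.

For $d\geq e$ and $g\in\Lambda_d$, let $g^H\in\Lambda_{d-e}$ be obtained by substituting the values of the cells of $\pi_H$ for part of the variables. On $H$, this substitution turns $\mc Y_k$ into the series $\mc Y_k$ for the parameter $a^H$. By Lemma \ref{lem:res}(a), the maps $I_{d-e}$ are regular at $a^H$. Consider the two families of maps
$$
g\mapsto\Res_HI_d(g)\qquad\text{and}\qquad g\mapsto\rho_H\,I_{d-e}\big|_{a^H}(g^H)\,,
$$
both equal to zero for $d\not\geq e$. They satisfy the same equations \eqref{eq:ds}, and they agree for $d=e$. By Lemma \ref{lem:J}, they agree for all $d$. The case $g=1$ is (b), since the sign in $Z_d^{\mathrm{inst}}$ is multiplicative in $d$.

At the generic point of $H$, no other fixed point has the same colors and values as $\pi_H$. Indeed, a nonempty diagram $\pi^{s'}$ contains the cell $(0,0)$, whose color and value occur in $\pi_H$ only if $s'$ is a translate of $s$. Apply \eqref{eq:rho} to a high power of a function which, on $H$, vanishes at all fixed points except $\pi_H$. We get $\rho_H=\Res_H\Eu(\pi_H)^{-1}$.

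By \eqref{eq:T}, the poles of $\rho_H$ lie on hyperplanes $a_{s'}=a_s-x$. Here $s'$ is a third box, in row $i+y$, with $0\leq x\leq m$ and $0\leq y\leq b=j-i$. Suppose that such a hyperplane is cut out on $H$ by a resonance $H'$ of depth $e$. Then $H'=(s,s',x)$ and $xy=mb$, or $H'=(s',t,m-x)$ and $(m-x)(b-y)=mb$. So $(x,y)=(m,b)$ or $(0,0)$, and $H'$ is a twin. This proves (c).

Finally, (d) is read off from the formula
\begin{equation}\label{eq:one}
Z^{\mathrm{inst}}_{\alpha_i}=-\sum_{c}\ \prod_{c'\neq c}(a_{i,c'}-a_{i,c})^{-1}\prod_{c'}(a_{i+1,c'}-a_{i,c}+1)^{-1}\,,
\end{equation}
which follows from \eqref{eq:T}. This completes the proof of Lemma \ref{lem:main}.\qed

\subsection{Proof of Theorem \ref{thm:main2}}\label{sec:end}

Let $\Phi=Z_d^{\mc W}-Z_d^{\mathrm{inst}}$, with $d\neq0$, and assume that the theorem holds in all smaller depths. By Lemma \ref{lem:main}(b), $\Phi$ has no pole along the resonances of depth less than $d$. So it has at most simple poles, along the resonances of depth exactly $d$.

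Let $H=(s,t,m)$ be one of them, with rows $i<j$, and suppose that $\rho=\Res_H\Phi$ is not zero. By Lemmas \ref{lem:res}(b) and \ref{lem:main}(c), the poles of $\rho$ are simple and lie on the twins of $H$. Hence
\begin{equation}\label{eq:squeeze}
-\#\{\text{twins of }H\}\leq\deg\rho\leq\sigma-\sum_kd_k(n_k+n_{k+1}-1)\,,
\end{equation}
where $\sigma$ is the number of resonances of depth $d$ parallel to $H$, including $H$. The second inequality follows from Lemma \ref{lem:main}(a), by writing $\Phi$ over the product of the equations of all resonances of depth $d$. There are three cases.

\emph{Case 1: $i\equiv j$.} Then $d=u\delta$ for some $u\geq1$, and $n_i\geq2$. A resonance of depth $d$ parallel to $H$ is determined by a divisor of $u$ and an order of the two boxes, so $\sigma\leq2u$. Since $\ell\geq2$, we have $2N-\ell\geq2n_i$. The right side of \eqref{eq:squeeze} is thus at most $2u-u(2N-\ell)\leq-2(n_i-1)$. The left side is $-(2n_i-4)$, a contradiction.

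\emph{Case 2: $i\not\equiv j$ and $|d|\geq2$.} Then $\sigma=1$, and
$$
\sum_kd_k(n_k+n_{k+1}-1)=m\Big(n_i+n_j-1+\sum_{i<k<j}(2n_k-1)\Big)>n_i+n_j-1\,.
$$
Since there are $n_i+n_j-2$ twins, this contradicts \eqref{eq:squeeze}.

\emph{Case 3: $d=\alpha_i$.} Then the two bounds in \eqref{eq:squeeze} coincide. So $\rho$ is a constant divided by the product of the equations of the twins, and this constant is determined by the homogeneous part of $\Phi$ of degree $1-n_i-n_{i+1}$. By symmetry we may assume that $s$ and $t$ are in the first column. Then the constant is zero by Lemma \ref{lem:main}(d), again a contradiction.

Hence $\Phi$ is a polynomial. Its degree is negative, so $\Phi=0$.\qed

\section{An example: the Bershadsky--Polyakov algebra}\label{sec:6}

Let $(n_1,n_2)=(2,1)$, and write $B=E^1$, $x=E^2_{11}$. Formula \eqref{eq:L} gives $L_{21}=B_{21}$, $L_{22}=z+B_{22}$, and
\begin{align*}
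L_{11}&=z^2+(x+B_{11})z+xB_{11}+(1-\kappa)\partial B_{11}-(B_{21})_{(-1)}B_{12}\,,\\
L_{12}&=xB_{12}+(1-\kappa)\partial B_{12}-(B_{22})_{(-1)}B_{12}\,.
\end{align*}
Put $a=a_{1,1}$, $b=a_{1,2}$ and $a_{2,1}=0$. A direct computation gives
$$
G_{\alpha_1}=(a-1)(b-1)\,,\qquad G_{\alpha_2}=-(\kappa-a-1)(\kappa-b-1)\,,
$$
in agreement with \eqref{eq:one}. In depth $\delta$ there are five fixed points, and Theorem \ref{thm:main2} reads
\begin{align*}
Z^{\mc W}_\delta={}&\frac1{\kappa(\kappa-a)(\kappa-b)(\kappa-a-1)(\kappa-b-1)}\\
&+\Big(\frac1{\kappa a(a-1)(a-b)(a-b+\kappa-1)}+\frac1{a(a-b)(\kappa-a)(\kappa-b-1)}+(a\leftrightarrow b)\Big)\,.
\end{align*}
For $(\kappa,a,b)=(5,2,3)$ the right side is $-7/75$. On the other hand, solving \eqref{eq:w} in the tensor product of Verma modules, we find
$$
w_\delta=\tfrac1{50}\big(-x[-1]-B_{11}[-1]+2B_{22}[-1]+7B_{12}[-1]B_{21}[0]\big)v\,.
$$
By \eqref{eq:chi}, the functional $\chi$ takes the values $-\frac13,\frac13,0,-\frac23$ on these four monomials. So $\chi(w_\delta)=-7/75$ as well.

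\end{document}
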